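# Modular forms of weight 1/2 modulo $p$ are theta series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Serre–Stark basis theorem holds over every ring in which the level is invertible. Consequently every mod $p$ modular form of half-integral weight and level prime to $p$ lifts to characteristic zero, which is false in weight one. The proof uses Borcherds products to turn a non-theta Fourier coefficient into a torsion point of a modular Jacobian that is ramified at a prime of good reduction. In characteristic zero, we also remove all the restrictions on the field, level and character from the theorem of Achimescu and Saha.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$, $q=e(\tau)$ and $\theta=\sum_{n\in\mathbb Z}q^{n^2}$. Let $4\mid N$. For squarefree $t\ge1$ with $4t\mid N$, let $m_t$ be the largest integer with $4tm_t^2\mid N$, and put
$$\theta_{t,r}=\sum_{n\equiv r\ (m_t)}q^{tn^2},\qquad 0\le r\le m_t/2 .$$

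### Previous results

Serre and Stark [SS], answering a question of Shimura, proved a theorem equivalent to the following: the $\theta_{t,r}$ are a basis of the complex modular forms of weight $1/2$ on $\Gamma_1(N)$. Over totally real fields, Gelbart–Piatetski-Shapiro [GP] and Shimura [S2] proved that theta series span the forms of all levels. Achimescu and Saha [AS] found a basis at a fixed level, assuming narrow class number one, a level with only non-split prime factors, and a character trivial on units.

These are characteristic zero results. Modular forms can also be defined over rings, and in low weight new forms can then appear. In weight one there are mod $p$ forms that do not lift, as Mestre found for $p=2$ and Buzzard [Bu] for odd $p$.

We use the geometric definition of half-integral weight forms, as in Ramsey [R]. Let $A=\mathbb Z[1/N]$. Let $X$ be the smooth proper model of $X_1(N)$ over $A$ in which $\infty$ is rational, and let $C$ be its divisor of cusps. As $\theta$ has no zeros in the upper half plane $\mathbb H$, its divisor is a $\mathbb Q$-divisor $\Sigma$ supported on $C$. For odd $\kappa>0$ and an $A$-algebra $R$, set
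$$M_{\kappa/2}(N;R)=\theta^\kappa H^0\big(X_R,\mathcal O(\lfloor\kappa\Sigma\rfloor)\big),\qquad
S_{\kappa/2}(N;R)=\theta^\kappa H^0\big(X_R,\mathcal O(\lceil\kappa\Sigma\rceil-C)\big).$$
For $R=\mathbb C$ these are the usual spaces of modular forms and cusp forms.

For $\kappa\ge5$, all mod $p$ forms lift because $H^1$ vanishes. For $\kappa=1,3$, semicontinuity gives lifting only outside an unspecified finite set of primes depending on $N$. The proof of Serre and Stark does not apply modulo $p$: it uses the Petersson product, $\ell$-adic boundedness of coefficients for varying $\ell$, and functional equations. Work such as [Br, ACR] concerns reductions of holomorphic characteristic zero forms, so it does not address lifting.

### New results

**Theorem A.** *For every $N$ divisible by $4$ and every $\mathbb Z[1/N]$-algebra $R$, the module $M_{1/2}(N;R)$ is free with basis $\{\theta_{t,r}\}$.*

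**Corollary 1.** *For every odd $\kappa>0$ and every $A$-algebra $R$,*
$$M_{\kappa/2}(N;R)=M_{\kappa/2}(N;A)\otimes R,\qquad S_{\kappa/2}(N;R)=S_{\kappa/2}(N;A)\otimes R .$$
*The groups $H^1$ of the corresponding line bundles on $X$ are torsion-free.*

**Corollary 2.** *Let $I\subset\mathbb C$ be a $\mathbb Z[1/N,\zeta_{2N}]$-submodule. Let $f$ be a weakly holomorphic form of weight $1/2$ on $\Gamma_1(N)$ whose principal parts at all cusps have coefficients in $I$. Then, after subtracting a complex linear combination of the $\theta_{t,r}$, all Fourier coefficients of $f$ lie in $I$.*

Here "principal part" means the terms with negative exponent.

**Theorem B**, stated in §6, gives a basis of the complex Hilbert modular forms of weight $1/2$ for every totally real field, level and character. It is much easier than Theorem A: it combines Shimura's spanning theorem with the last step of our proof.

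To my knowledge, Theorem A, Corollary 2 and the cases $\kappa=1,3$ of Corollary 1 are new, although I could not search the literature. I do not treat characteristics dividing $N$, or Hilbert modular forms modulo $p$.

### The idea

Lift a mod $p$ form to a weakly holomorphic form $f$ whose principal parts are divisible by $p$. Suppose a prime $\ell\nmid 3Np$ divides $t$ exactly once. We realize the $t$-th coefficient of $f$ through the first coefficients of Borcherds products on a modular curve with good reduction at $\ell$.

Each product has divisor $pZ$, where $Z$ defines a torsion point of the Jacobian. An element of inertia at $\ell$ sends $Z$ to $-Z$, but it must fix all $p$-power torsion. So the product is essentially a $p$-th power, and the coefficient vanishes modulo $p$.

The products are variants of the twisted products of Zagier [Z] and Bruinier–Ono [BO].

## 2. Preliminaries

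Fix a prime $p\nmid N$, necessarily odd. Let $E\subset\mathbb C$ be the field generated by the roots of unity of order prime to $p$. Let $O\subset E$ be the valuation ring of a prime above $p$. Its maximal ideal is $pO$ and its residue field is $k=\overline{\mathbb F}_p$. It contains the square roots of all elements of $\mathbb Z_{(p)}^\times$.

For $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma_0(4)$, put
$$j(\gamma,\tau)=\theta(\gamma\tau)/\theta(\tau)=\varepsilon_d^{-1}\left(\tfrac cd\right)(c\tau+d)^{1/2},$$
where $\varepsilon_d=1$ or $i$ according as $d\equiv1$ or $3\pmod 4$. Let $\chi_t=\left(\frac{4t}{\cdot}\right)$, an even character modulo $4t$ for $t\geq 1$.

Let $\mathcal G$ be the group of pairs $(g,\phi)$, where $g\in GL_2(\mathbb Z_{(p)})$ has positive determinant and $\phi$ is a holomorphic square root of $c\tau+d$. It acts by $f|(g,\phi)=\phi^{-1}\cdot(f\circ g)$. The subgroup above $SL_2(\mathbb Z)$ is $Mp_2(\mathbb Z)$.

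For $\Gamma\subset\Gamma_1(4)$ put $\Gamma^*=\{(\gamma,j(\gamma,\cdot)):\gamma\in\Gamma\}$. A weight $1/2$ form *on* $\Gamma$ is one fixed by $\Gamma^*$. For $4\mid n$, the group $\Gamma(n)^*$ is normal in $Mp_2(\mathbb Z)$.

### The space $W$

Let $\mathcal A$ consist of the weakly holomorphic weight $1/2$ forms $f$, on some $\Gamma(n)$ with $4\mid n$ and $p\nmid n$, such that $f|\gamma$ has coefficients in $O$ for all $\gamma\in Mp_2(\mathbb Z)$. Let $\mathcal H\subset\mathcal A$ consist of those $f$ for which the principal parts of all $f|\gamma$ have coefficients in $pO$. Define
$$W=\mathcal H/p\mathcal A .$$
Let $W(N)$ be the image of the forms in $\mathcal H$ on $\Gamma_1(N)$. We write $a_f(m)$ for Fourier coefficients at $\infty$.

**(W1)** *$\mathcal G$ acts on $W$.* Every element of $\mathcal G$ is an element of $Mp_2(\mathbb Z)$ times an upper triangular element. The latter keeps the level prime to $p$, multiplies coefficients by units of $O$, and preserves the signs of exponents.

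**(W2)** *An element of $W$ is determined by its expansion at $\infty$.* Up to a unit of $\mathbb Z[\frac12,\zeta_8]$, each $\theta|\gamma$ is $\theta(\tau)$, some $\theta((\tau+b)/4)$ with $b\in\mathbb Z$, or $\sum q^{(n+1/2)^2}$. Each of these has unit leading coefficient. So (W2) is the $q$-expansion principle [DR] for the modular function $f/\theta$.

**(W3)** *$M_{1/2}(N;k)\subset W(N)$.* Given $\theta\bar\varphi\in M_{1/2}(N;k)$, lift $\bar\varphi$ to a function $\varphi$ on the affine curve $(X\setminus C)_O$. Then $\theta\varphi\in\mathcal A$. The conditions on $\bar\varphi$ at the cusps say exactly that $\theta\varphi\in\mathcal H$.

**(W4)** *The classical operators act.* For $f$ on $\Gamma_1(N)$, put $\langle d\rangle f=j(\gamma,\tau)^{-1}f(\gamma\tau)$, where $\gamma\in\Gamma_0(N)$ has lower right entry $d$. Note that $\langle-1\rangle=1$. For a prime $\ell\nmid Np$, the Hecke operator $T_{\ell^2}$ of [S1] satisfies
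$$a_{T_{\ell^2}f}(m)=a_f(\ell^2m)+\ell^{-1}\left(\tfrac m\ell\right)a_{\langle\ell\rangle f}(m)+\ell^{-1}a_{\langle\ell^2\rangle f}(m/\ell^2).\tag{1}$$
These operators are $O$-linear combinations of elements of $\mathcal G$, so they preserve $W(N)$. Similarly, for $p\nmid M$, keeping only the exponents in given residue classes modulo $M$ is a combination of translations. It maps $W(N)$ into $W(NM^2)$.

**(W5)** *Theta series.* Let $s\in\mathbb Z_{(p)}^\times$ be positive, and let $\varphi:\mathbb Z\to O$ have period $M$ prime to $p$. Put $\vartheta_{s,\varphi}=\sum_x\varphi(x)q^{sx^2}$, a weight $1/2$ form of level prime to $p$. Poisson summation gives
$$\vartheta_{s,\varphi}(-1/\tau)=\Big(\frac{-i\tau}{2s}\Big)^{1/2}\sum_{y\in\mathbb Z}\hat\varphi(y)\,q^{y^2/(4sM^2)},\qquad \hat\varphi(y)=\frac1M\sum_{x\bmod M}\varphi(x)e(xy/M).\tag{2}$$
The $O$-span of these series is also stable under upper triangular elements. Hence it is $\mathcal G$-stable and lies in $\mathcal H$. Let $\Theta\subset W$ be its image.

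### Three lemmas

**Lemma 1.** *If all exponents occurring in $g\in W$ lie in $p\mathbb Z$, then $g=0$.*

*Proof.* The square $g^2$ is a mod $p$ modular form of weight one and level prime to $p$, holomorphic at the cusps. It is killed by $q\,d/dq$. By Katz [K], this operator is injective in weights $1,\dots,p-2$. ∎

The next lemma is in the spirit of Ihara's lemma.

**Lemma 2.** *Let $\ell\ne p$ be a prime. If $v\in W/\Theta$ is fixed by the translations $\tau\mapsto\tau+b$ for all $b\in\mathbb Z[1/\ell]$, then $v=0$.*

*Proof.* We use the standard adelic description of the theta multiplier [Ge]. The determinant one subgroup of $\mathcal G$ is dense in the metaplectic double cover of $SL_2(\mathbb A_f^{p})$, where $\mathbb A_f^p$ denotes the finite adeles away from $p$. The groups $\Gamma(n)^*$ form a basis of neighbourhoods of $1$ for the induced topology. So the action on $W/\Theta$ extends to a smooth action of this cover. The nontrivial element of the kernel of the cover acts by $-1$.

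Let $H$ be the stabilizer of $v$ in the double cover of $SL_2(\mathbb Q_\ell)$. The closure of $\mathbb Z[1/\ell]$ in $\mathbb A_f^p$ contains $\mathbb Q_\ell$. So the image of $H$ in $SL_2(\mathbb Q_\ell)$ is open and contains the upper unipotent subgroup $U$.

Being open, this image contains an element that is not upper triangular, and hence a conjugate of $U$ different from $U$. Two such subgroups generate $SL_2(\mathbb Q_\ell)$, so $H$ surjects onto $SL_2(\mathbb Q_\ell)$. The local metaplectic cover does not split, so $H$ contains its kernel. Thus $v=-v$. ∎

The third lemma is a variant of a computation of Bruinier [Br].

**Lemma 3.** *Let $g\in W(N)$, let $\ell\nmid Np$ be prime, and let $\ell\nmid m_0$. Suppose $a_g(m)=0$ for all $m\equiv m_0\pmod\ell$. Then for all $m$,*
$$a_g(\ell^2m)=-\left(\tfrac{m_0}\ell\right)a_{\langle\ell\rangle g}(m).$$

*Proof.* The hypothesis says that
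$$\sum_{u\bmod \ell}e(-um_0/\ell)\,g(\tau+u/\ell)=0\quad\text{in }W.\tag{3}$$
Choose $\delta>0$ with $\ell\delta\equiv1\pmod N$, and integers $\alpha,\beta$ with $\ell^2\alpha\delta-\beta N=1$. Put
$$\omega=\begin{pmatrix}\ell\alpha&\beta/\ell\\ \ell N&\ell\delta\end{pmatrix}.$$
We compute with a lift of $g$ on $\Gamma_1(N)$. Since $\omega\tau=\begin{pmatrix}\alpha&\beta\\N&\ell^2\delta\end{pmatrix}(\ell^2\tau)$ and $\ell^2\delta\equiv\ell\pmod N$,
$$g(\omega\tau)=\varepsilon_\ell^{-1}\left(\tfrac N\ell\right)\ell\,(N\tau+\delta)^{1/2}\,(\langle\ell\rangle g)(\ell^2\tau).$$

For $\ell\nmid u$, choose $v_u<0$ with $uv_uN^2\equiv-1\pmod\ell$. Then
$$\begin{pmatrix}1&u/\ell\\0&1\end{pmatrix}\omega\begin{pmatrix}1&-v_u/\ell\\0&1\end{pmatrix}\in\Gamma_1(N).$$
Its bottom row is $(\ell N,d)$ with $d=\ell\delta-Nv_u>0$. Quadratic reciprocity gives $\left(\frac{\ell N}d\right)=\left(\frac d\ell\right)=\left(\frac{Nu}\ell\right)$. Therefore
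$$g(\omega\tau+u/\ell)=\left(\tfrac{Nu}\ell\right)\sqrt\ell\,(N\tau+\delta)^{1/2}g(\tau+v_u/\ell).$$

Applying $\omega$ to (3) now gives, in $W$,
$$\varepsilon_\ell^{-1}\ell\,(\langle\ell\rangle g)(\ell^2\tau)+\sqrt\ell\sum_{u\not\equiv0}\left(\tfrac u\ell\right)e(-um_0/\ell)\,g(\tau+v_u/\ell)=0 .$$
Take the coefficient of $q^{\ell^2m}$. The resulting Gauss sum is $\left(\frac{-m_0}\ell\right)\varepsilon_\ell\sqrt\ell$, and $\varepsilon_\ell^2=\left(\frac{-1}\ell\right)$. The lemma follows. ∎

## 3. Borcherds products and inertia

This section proves the main step.

**Proposition 4.** *Let $f\in\mathcal H$ be a form on $\Gamma_1(N)$, and let $t\ge1$ be prime to $p$. Suppose some prime $\ell\nmid3N$ divides $t$ exactly once. Then $a_f(t)\in pO$.*

Put $n=Nt$, $n_0=n/\ell$ and $N'=Nn_0$. Then $\ell\ge5$, $\ell\neq p$ and $\ell\nmid N'$. Fix a positive integer $\nu\equiv1\pmod{n_0}$ that is a quadratic nonresidue modulo $\ell$. Then $\chi_t(\nu)=-1$ and $\langle\nu\rangle f=f$.

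### 3.1. A lattice

Let $V$ be the space of rational polynomials in $w$ of degree at most $2$, with the quadratic form $Q=t\cdot\mathrm{disc}$ of signature $(2,1)$. The group $SL_2(\mathbb Q)$ acts on $V$ isometrically, as on binary quadratic forms. Use the coordinates
$$(a,r,c)\ \longleftrightarrow\ -\frac a{4t}w^2+\frac r{2t}w+\frac cn,\qquad Q(a,r,c)=\frac{r^2}{4t}+\frac{ac}n .$$
The lattice $L=n\mathbb Z\times2t\mathbb Z\times n\mathbb Z$ is even, and its dual is $L'=\mathbb Z^3$. Put $D=L'/L$.

The Weil representation $\rho$ of $Mp_2(\mathbb Z)$ on $\mathbb C[D]$ is given on the usual generators by
$$\rho(T)\mathfrak e_x=e(Q(x))\mathfrak e_x,\qquad \rho(S)\mathfrak e_x=\frac{e(-1/8)}{\sqrt{|D|}}\sum_{y\in D}e(-(x,y))\mathfrak e_y .$$
Its matrix entries lie in $O$. See [St] for the standard properties of Weil representations used below.

A weakly holomorphic weight $1/2$ form $F=\sum_xF_x\mathfrak e_x$ has *type* $\rho$ if $F|\gamma=\rho(\gamma)F$ for all $\gamma\in Mp_2(\mathbb Z)$. We use two published theorems about such forms.

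**McGraw's theorem** [M]. *The forms of type $\rho$ have a basis with integer Fourier coefficients.* (The weakly holomorphic case follows from the holomorphic case on multiplying by powers of $\Delta$.)

**Borcherds' theorem** [B1, Theorem 13.3], [B2]. *Let $F$ have type $\rho$, with $F_x=\sum_mC(x,m)q^m$, all $C(x,m)\in\mathbb Z$, and $C(0,0)=0$. Let $\Gamma\subset SL_2(\mathbb Z)$ be a subgroup of finite index whose action on $V$ preserves $L$ and whose induced action on $\mathbb C[D]$ fixes $F$. Then there is a meromorphic function $\Psi$ on $\mathbb H$ with the following properties.*

1. *Some positive power of $\Psi$ is a modular function for $\Gamma$, meromorphic at the cusps.*
2. *The order of $\Psi$ at $w\in\mathbb H$ is $\sum C(P,Q(P))$, summed over the $P\in L'/\pm1$ with $Q(P)<0$ and $P(w)=0$.*
3. *For some $\mu\in\mathbb Q$ and all $w$ of large imaginary part,*
$$\Psi(w)=e(\mu w)\prod_{r\ge1}\ \prod_{c\bmod n}\Big(1-e\big(\tfrac{rw}{2t}+\tfrac cn\big)\Big)^{C((0,r,c),\,r^2/4t)} .$$

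The expansion in (3) is Borcherds' expansion for $z=(0,0,n)$ and $z'=(1,0,0)$. Statement (1) includes the finiteness of the order of the multiplier, which is proved in [B2].

### 3.2. A form of type $\rho$ attached to $f$

Write $\rho=\rho_U\otimes\rho_t$, corresponding to the coordinates $(a,c)\in(\mathbb Z/n)^2$ and $r\in\mathbb Z/2t$. Put
$$\mathfrak u_{(a,d)}=\frac1n\sum_{c\bmod n}e(-dc/n)\,\mathfrak e_{(a,c)} .$$
Directly from the definitions, $\rho_U(T)\mathfrak u_{(a,d)}=\mathfrak u_{(a,d-a)}$ and $\rho_U(S)\mathfrak u_{(a,d)}=\mathfrak u_{(-d,a)}$. Hence
$$\rho_U(\gamma)\mathfrak u_v=\mathfrak u_{v\gamma^{-1}}.\tag{4}$$

For $\tilde\gamma=(\gamma,\phi)$ with $\gamma\in\Gamma_0(4t)$ of lower right entry $d$, the vector $\mathfrak e_0$ is an eigenvector of $\rho_t(\tilde\gamma)$. The series $\sum_{r\in\mathbb Z}q^{r^2/4t}\mathfrak e_r$ has type $\rho_t$ and $0$-component $\theta(t\tau)$. This determines the eigenvalue:
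$$\rho_t(\tilde\gamma)\mathfrak e_0=\chi_t(d)\,\frac{j(\gamma,\tau)}{\phi(\tau)}\,\mathfrak e_0.\tag{5}$$

In particular $\Gamma_1(n)^*$ fixes $\mathfrak u_{(0,1)}\otimes\mathfrak e_0$, and we may define
$$F=\sum_{\gamma\in\Gamma_1(n)\backslash SL_2(\mathbb Z)}(f|\tilde\gamma)\;\rho(\tilde\gamma)^{-1}\big(\mathfrak u_{(0,1)}\otimes\mathfrak e_0\big).$$
The summands do not depend on the choice of lifts $\tilde\gamma$. The form $F$ has type $\rho$. Its coefficients lie in $O$, and those of its principal part lie in $pO$.

By (4), only $\gamma\in\Gamma_0(n)$ contribute to the components with $a=0$. By (5),
$$F_{(0,r,c)}=0\ \text{ for }r\not\equiv0\ (2t),\qquad F_{(0,0,c)}=\frac1n\sum_{d\in(\mathbb Z/n)^\times}e(-dc/n)\,\chi_t(d)\,\langle d\rangle f.\tag{6}$$
Writing $\zeta=e(1/n)$, we deduce
$$F_{(0,0,\nu c)}=-F_{(0,0,c)},\tag{7}$$
$$\sum_{c\bmod n}\zeta^cF_{(0,0,c)}=f.\tag{8}$$

### 3.3. The level on the orthogonal side is prime to $\ell$

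**Claim.** *The action of $\Gamma(N')$ on $V$ preserves $L$, and the induced action on $\mathbb C[D]$ fixes $F$.*

Write $D=D_\ell\oplus D^\ell$, where $D_\ell$ is the $\ell$-part. Let $V_{\mathbb Z}$ be the lattice of polynomials with integer coefficients. Then
$$NV_{\mathbb Z}\subset L\subset L'\subset n^{-1}V_{\mathbb Z}.$$
After tensoring with $\mathbb Z_\ell$, the lattices $L$ and $L'$ become $V_{\mathbb Z}\otimes\mathbb Z_\ell$ and $\ell^{-1}V_{\mathbb Z}\otimes\mathbb Z_\ell$. So $\Gamma(N')$ preserves $L$, acts trivially on $D^\ell$, and acts on $D_\ell$ through an isometric action of $SL_2(\mathbb F_\ell)$.

Next consider the Weil representation on $\mathbb C[D]=\mathbb C[D_\ell]\otimes\mathbb C[D^\ell]$. By normality, $\Gamma(n_0)^*$ fixes every $f|\tilde\gamma$, hence every component of $F$. So the values of $F$ are fixed by $\rho(\Gamma(n_0)^*)$. This group acts trivially on $\mathbb C[D^\ell]$, since $D^\ell$ has level $n_0$. On $\mathbb C[D_\ell]$ it acts through its surjection onto $SL_2(\mathbb F_\ell)$. Thus $F$ takes values in $\mathcal I\otimes\mathbb C[D^\ell]$, where $\mathcal I$ is the space of invariants of the Weil representation $\mathbb C[D_\ell]$.

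The space $D_\ell$ is the orthogonal sum of a hyperbolic plane and a line over $\mathbb F_\ell$. As in (4), its Weil representation is the permutation representation on $\mathbb F_\ell^2$ tensored with the Weil representation $\varpi$ of the line. The two orbits on $\mathbb F_\ell^2$ give
$$\dim\mathcal I=\dim\varpi^{SL_2(\mathbb F_\ell)}+\dim\varpi^{T}=0+1,$$
because $\varpi^T=\mathbb C\mathfrak e_0$ and $S$ does not fix $\mathfrak e_0$.

Isometries of $D_\ell$ commute with the Weil representation, so they act on the line $\mathcal I$ by a character. Since $\ell\ge5$, the group $SL_2(\mathbb F_\ell)$ has no nontrivial characters. This proves the claim.

### 3.4. Passing to integer coefficients

By McGraw's theorem, $F$ is an $E$-linear combination of finitely many forms of type $\rho$ with integer coefficients. So its coefficients lie in a number field $E_0\subset E$ and have bounded denominators.

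Choose $s\in\mathcal O_{E_0}$, a unit in $O$, such that $sF$ has coefficients in $\mathcal O_{E_0}$ and principal part divisible by $p$ in $\mathcal O_{E_0}$. This is possible by the Chinese remainder theorem, since both conditions already hold at the prime defining $O$. Expand in a $\mathbb Z$-basis $(\xi_i)$ of $\mathcal O_{E_0}$:
$$sF=\sum_i\xi_iF^{(i)}.$$

By McGraw's theorem again, each $F^{(i)}$ has type $\rho$. It has integer coefficients and principal part divisible by $p$. It inherits the vanishing in (6), the relation (7), and the invariance in §3.3, since these are linear conditions defined over $\mathbb Q$.

Fix $i$, and let $C_c(m)$ be the $m$-th coefficient of $F^{(i)}_{(0,0,c)}$. By (8), it suffices to prove
$$\sum_{c\bmod n}\zeta^cC_c(t)\in pO.\tag{9}$$

### 3.5. The torsion point

By (7), $F^{(i)}_0=0$. So Borcherds' theorem applies to $F^{(i)}$ with $\Gamma=\Gamma(N')$. Writing now $q=e(w)$, we obtain
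$$\Psi=q^\mu\prod_{b\ge1}\prod_{c\bmod n}(1-\zeta^cq^b)^{C_c(tb^2)}.\tag{10}$$
Its zeros and poles in $\mathbb H$ are CM points, and their orders are divisible by $p$. Choose $h\ge1$ such that $\Phi=\Psi^h$ is a rational function on $X(N')$.

We use the standard model of $X(N')$ over $\mathbb Q(\zeta_{N'})$. Its cusps are rational, and the Galois action on its functions is the action on their Fourier coefficients. It has good reduction at all primes not dividing $N'$ [DR]. By (10), $\Phi$ is defined over $\overline{\mathbb Q}$.

Choose $\sigma$ in an inertia subgroup at $\ell$ of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ with $\sigma(\zeta_\ell)=\zeta_\ell^\nu$. It fixes all roots of unity of order prime to $\ell$. Hence it fixes $\mathbb Q(\zeta_{N'})$, and $\sigma(\zeta)=\zeta^\nu$.

By (7) and (10), $\Phi\cdot\Phi^\sigma=q^{2h\mu}$. A nonconstant power of $q$ is not a modular function. So $\mu=0$ and
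$$\Phi^\sigma=\Phi^{-1}.$$
As $\sigma$ fixes every cusp, $\Phi$ has no zeros or poles at the cusps. As $\Gamma(N')$ acts freely on $\mathbb H$, we conclude that
$$\operatorname{div}\Phi=hp\,Z,\qquad \sigma Z=-Z,$$
where $Z$ is a degree zero divisor with integer coefficients, supported on CM points.

The class $[Z]$ is a torsion point of the Jacobian. Choose $h'\geq1$ prime to $p$ such that $h'[Z]$ has $p$-power order. The Jacobian has good reduction above $\ell$, and $\ell\ne p$, so $\sigma$ fixes $h'[Z]$. But $\sigma$ also negates it. Since $p$ is odd, $h'[Z]=0$.

Thus $h'Z=\operatorname{div}G$ for a function $G$ defined over a number field, and $\Phi^{h'}$ is a constant multiple of $G^{hp}$. Taking logarithmic derivatives and cancelling $h$,
$$q\frac{d}{dq}\log\Psi=\frac p{h'}\;q\frac d{dq}\log G.\tag{11}$$

It remains to see that $q\frac d{dq}\log G$ is integral above $p$. Singular moduli are algebraic integers. So there is a monic $B\in\mathbb Z[x]$ such that $B(J)G$ and $B(J)G^{-1}$ are holomorphic on $\mathbb H$, where $J=q^{-1}+744+\cdots$ is the modular invariant. These two modular functions have bounded denominators. Since $B(J)$ is a unit of $\mathbb Z((q))$, so do $G$ and $G^{-1}$.

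Fix a prime above $p$. The Gauss norm on power series with bounded coefficients is multiplicative. So after scaling $G$, both $G$ and $G^{-1}$ are integral at that prime. Hence so is $q\frac d{dq}\log G$.

The coefficient of $q$ on the left of (11) is $-\sum_c\zeta^cC_c(t)$. This proves (9), and with it Proposition 4. ∎

## 4. Every form in $W(N)$ is a sum of theta series

**Proposition 5.** *Let $f\in W(N)$, and let $\ell\nmid3Np$ be prime. Then $a_f(m)=0$ whenever $v_\ell(m)$ is odd.*

*Proof.* First suppose $p\nmid m$. The case $v_\ell(m)=1$ is Proposition 4. For $\ell\mid m$, formula (1) reads
$$a_f(\ell^2m)=a_{T_{\ell^2}f}(m)-\ell^{-1}a_{\langle\ell^2\rangle f}(m/\ell^2).$$
Induction, simultaneously for all $f\in W(N)$, gives every odd valuation.

Now fix an odd $i$. By (W4), the series $\sum_{v_\ell(m)=i}a_f(m)q^m$ lies in $W$. We have just shown that all its exponents are divisible by $p$. It vanishes by Lemma 1. ∎

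**Proposition 6.** *$W(N)\subset\Theta$.*

*Proof.* Let $f\in W(N)$. By Proposition 5, its nonzero exponents lie in the square classes of the squarefree divisors of $3Np$. Choose a finite set $\mathcal S$ of primes, with $p\notin\mathcal S$, such that

- $\mathcal S$ contains all primes other than $p$ dividing $3N$;
- these square classes have distinct images in $\prod_{\ell\in\mathcal S}\mathbb Q_\ell^\times/\mathbb Q_\ell^{\times2}$.

This is possible because a rational nonsquare is a nonsquare in infinitely many $\mathbb Q_\ell$.

For $\mathcal S'\subset\mathcal S$ and a tuple $\mathbf i=(i_\ell)_{\ell\in\mathcal S'}$ of nonnegative integers, let $f_{\mathcal S',\mathbf i}\in W$ be the part of $f$ with $v_\ell(m)=i_\ell$ for all $\ell\in\mathcal S'$. We show that $f_{\mathcal S',\mathbf i}\in\Theta$ by downward induction on $\mathcal S'$. The case $\mathcal S'=\emptyset$ is the proposition.

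*The case $\mathcal S'=\mathcal S$.* Once the valuations of $m$ at $\mathcal S$ are fixed, its local square classes at $\mathcal S$ are determined by congruences modulo powers of primes in $\mathcal S$. By (W4), $f_{\mathcal S,\mathbf i}$ is therefore a finite sum of forms $g\in W(N_1)$, each supported on a single set
$$\{sx^2:\ x\ge1,\ (x,N_1)=1\}.\tag{12}$$
Here $N_1$ has exactly the prime factors in $\mathcal S$, and the integer $s$ has its prime factors in $\mathcal S\cup\{p\}$.

If $p\mid s$, then $g=0$ by Lemma 1. Otherwise enlarge $N_1$ so that $4s\mid N_1$. For a prime $\ell\nmid N_1p$, apply Lemma 3 with $\left(\frac{m_0}\ell\right)=-\chi_s(\ell)$. It gives
$$a_g(\ell^2m)=\chi_s(\ell)\,a_{\langle\ell\rangle g}(m)\quad\text{for all }m.$$
In particular $\langle\ell\rangle g$ is again supported on (12), so we can iterate:
$$a_g(sx^2)=\chi_s(x)\,a_{\langle x\rangle g}(s)\qquad\text{for }(x,N_1p)=1 .$$
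The right side defines an even function $\varphi$ on $(\mathbb Z/N_1)^\times$. Extend it by zero to $\mathbb Z/N_1$. All exponents of $g-\frac12\vartheta_{s,\varphi}$ are then divisible by $p$. By Lemma 1, $g=\frac12\vartheta_{s,\varphi}\in\Theta$.

*The inductive step.* Let $g=f_{\mathcal S',\mathbf i}$, and choose $\ell\in\mathcal S\setminus\mathcal S'$. For $h\geq0$, the part $g_h$ of $g$ with $v_\ell(m)<h$ lies in $\Theta$ by induction. For $b\in\ell^{-h}\mathbb Z$,
$$g(\tau+b)-g(\tau)=g_h(\tau+b)-g_h(\tau)\in\Theta .$$
So the image of $g$ in $W/\Theta$ is fixed by all translations in $\mathbb Z[1/\ell]$. By Lemma 2, $g\in\Theta$. ∎

**Proposition 7.** *The $\theta_{t,r}$ are a basis of $M_{1/2}(N;k)$.*

*Proof.* By [SS] and the $q$-expansion principle, they lie in $M_{1/2}(N;A)$. Their sets of nonzero exponents are disjoint and their nonzero coefficients are $1$ or $2$. So they are linearly independent over $k$.

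Let $f\in M_{1/2}(N;k)$. By (W3) and Proposition 6, $f\in\Theta$. Collecting square classes, write
$$f=\sum_t\sum_{x\in\mathbb Z}\varphi_t(x)q^{tx^2/b^2}.$$
Here the $t$ are distinct and squarefree, and the $\varphi_t$ are even, periodic and $k$-valued. The integers $t$ and $b$ and the periods are prime to $p$. The exponents of $f$ are integers, so $\varphi_t(x)=0$ unless $b\mid x$. We may thus take $b=1$. Let $M$ be a common period prime to $p$.

Since $f$ has level $N$, the exponents of $f|S$ lie in $\frac1N\mathbb Z$. In (2), different $t$ contribute different nonzero exponents, and $\hat\varphi_t$ is even. Hence
$$\hat\varphi_t(y)\neq0\ \Longrightarrow\ \frac N{4t}\Big(\frac yM\Big)^2\in\mathbb Z .$$
Write $y/M=u/d$ in lowest terms. Since $\hat\varphi_t$ has period $M$, we may change $u$ modulo $d$ to make it prime to $2td$. Then $4td^2\mid N$.

So $\varphi_t=0$ unless $4t\mid N$. In that case Fourier inversion shows that $\varphi_t$ has period $m_t$. Thus $f$ is a combination of the $\theta_{t,r}$. ∎

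## 5. Proofs of Theorem A and the corollaries

The cohomology of a line bundle $\mathcal L$ on $X$, after any base change, is computed by a single map of finite free $A$-modules. This gives the following standard criterion.

$(*)$ *If $h^0(\mathcal L)$ is the same on all geometric fibres, then $H^1(X,\mathcal L)$ is free and $H^0(X,\mathcal L)$ commutes with every base change.*

**Proof of Theorem A.** By [SS] and Proposition 7, the $\theta_{t,r}$ are a basis on every geometric fibre. By $(*)$ they are a basis over $A$, and then over every $R$. ∎

**Proof of Corollary 1.** We verify the hypothesis of $(*)$ in the remaining cases.

*Cusp forms of weight $1/2$.* Let $\mathcal S$ now be the set of primes dividing $N$, and put $\mathbb Z_{\mathcal S}=\prod_{\ell\in\mathcal S}\mathbb Z_\ell$. By Theorem A, a form is a tuple $(\varphi_t)$ of even functions on the quotients $\mathbb Z/m_t$ of $\mathbb Z_{\mathcal S}$. The group $\{\pm1\}^{\mathcal S}$ acts on such tuples. Since $2\in A^\times$, we have $M_{1/2}(N;A)=M^+\oplus M^-$, where $M^+$ is the module of invariants and $M^-$ is the sum of the other eigenspaces.

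By [SS, Theorem B], the complex cusp forms are spanned by the theta series of characters that are not totally even. That is, they form $M^-\otimes\mathbb C$. So it suffices to show that $M^+\otimes k$ contains no nonzero cusp form.

In characteristic zero, the constant term of $f$ at a cusp $b\in\mathbb Z[1/N]$ is, up to a unit of $O$ independent of $f$,
$$\lim_{y\to0^+}\sqrt{2y}\,f(b+iy)=\sum_tt^{-1/2}\int_{\mathbb Z_{\mathcal S}}\varphi_t(x)\,e(btx^2)\,dx .$$
The integrals are finite averages with denominators prime to $p$, so this formula reduces modulo $p$. The characters $z\mapsto e(bz)$ span the locally constant functions $\xi:\mathbb Z_{\mathcal S}\to k$. So a cusp form over $k$ satisfies
$$\sum_tt^{-1/2}\int\varphi_t(x)\,\xi(tx^2)\,dx=0\quad\text{for all }\xi .$$

Fix $t$, and fix $x_0\in\mathbb Z_{\mathcal S}$ with all components nonzero. Let $U=\prod_{\ell\in\mathcal S}(1+\ell^h\mathbb Z_\ell)$ with $h$ large, and let $\xi$ be the indicator function of $\{tx_0^2u^2:u\in U\}$. By parity of valuations, only this $t$ contributes. For a form in $M^+\otimes k$ we obtain
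$$2^{|\mathcal S|}\operatorname{vol}(x_0U)\,\varphi_t(x_0)=0 .$$
The volume is a unit of $A$. Such $x_0$ represent all classes modulo $m_t$, so $\varphi_t=0$.

*Higher weights.* The differential $\theta^4\,dq/q$ has divisor $K_X=4\Sigma-C$ on $X$. There are no vertical components, because its expansion begins with $1$ and the fibres are irreducible. Now
$$K_X-\lfloor\Sigma\rfloor=\lceil3\Sigma\rceil-C,\qquad K_X-(\lceil\Sigma\rceil-C)=\lfloor3\Sigma\rfloor .$$
So Serre duality and Riemann–Roch deduce both cases of weight $3/2$ from weight $1/2$. For $\kappa\ge5$, both divisors have degree greater than $\deg K_X$, so $H^1$ vanishes on every fibre. ∎

**Proof of Corollary 2.** Let $\Lambda=\mathbb Z[1/N,\zeta_{2N}]$, and let $\mathcal L=\mathcal O(\lfloor\Sigma\rfloor)$ on $X_\Lambda$. For $h$ large, consider the exact sequence
$$H^0(\mathcal L(hC))\xrightarrow{\ \pi\ }\Pi:=H^0\big(\mathcal L(hC)/\mathcal L\big)\longrightarrow H^1(\mathcal L).$$
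By the description of the $\theta|\gamma$ in (W2), multiplication by $\theta$ identifies $\Pi$ with the principal parts of bounded order having coefficients in $\Lambda$.

Since $H^1(\mathcal L)$ is torsion-free and $\Lambda$ is Dedekind, the image of $\pi$ is a projective direct summand of $\Pi$. So there is a $\Lambda$-linear map $\lambda:\Pi\to H^0(\mathcal L(hC))$ with $\pi\lambda\pi=\pi$.

Extend scalars to $\mathbb C$. The form $\theta\cdot\lambda\pi(f/\theta)$ has coefficients in $I$ and the same principal parts as $f$. The difference is holomorphic, so it is a combination of the $\theta_{t,r}$. ∎

## 6. All totally real fields, in characteristic zero

Let $K$ be any totally real field, with ring of integers $\mathfrak o$ and different $\mathfrak d$. We follow the normalizations of [AS, S2]. Put $e_K(z)=e(\sum_i z_i)$ and $\theta_K(z)=\sum_{x\in\mathfrak o}e_K(x^2z/2)$. For an ideal $\mathfrak c$ divisible by $4$, let
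$$\Gamma_{\mathfrak c}=\Big\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(K):\ a,d\in\mathfrak o,\ b\in2\mathfrak d^{-1},\ c\in2^{-1}\mathfrak{cd}\Big\}.$$
Let $\Gamma^1_{\mathfrak c}$ be the subgroup with $a\equiv1\pmod{\mathfrak c}$. Let $M(\mathfrak c)$ be the space of holomorphic modular forms on $\Gamma^1_{\mathfrak c}$ with automorphy factor $\theta_K(\gamma z)/\theta_K(z)$. For a character $\psi$ of $(\mathfrak o/\mathfrak c)^\times$, let $M(\mathfrak c,\psi)$ be the subspace on which $\Gamma_{\mathfrak c}$ acts by $\psi(a)$. It is zero unless $\psi(-1)=1$.

Let $t$ run through representatives of the totally positive elements of $K$ modulo squares. Write $t\mathfrak o=\mathfrak s_t\mathfrak a_t^{-2}$, with $\mathfrak s_t$ integral and squarefree. Only finitely many $t$ satisfy $4\mathfrak s_t\mid\mathfrak c$. For these, let $\mathfrak m_t$ be the ideal, largest under divisibility, with $4\mathfrak s_t\mathfrak m_t^2\mid\mathfrak c$. Let $\epsilon_t$ be the Dirichlet character modulo $4\mathfrak s_t$ attached to $K(\sqrt t)/K$.

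For a function $\eta$ on $K$ that is supported on a lattice and periodic under a lattice, put
$$\vartheta_{t,\eta}(z)=\sum_{x\in K}\eta(x)\,e_K(tx^2z/2).$$

**Theorem B.** *The map $(\eta_t)\mapsto\sum_t\vartheta_{t,\eta_t}$ is an isomorphism*
$$\bigoplus_{t:\ 4\mathfrak s_t\mid\mathfrak c}\{\text{even functions on }\mathfrak a_t/\mathfrak m_t\mathfrak a_t\}\ \xrightarrow{\ \sim\ }\ M(\mathfrak c).$$
*Suppose $\psi(-1)=1$. Let $\psi_t$ be the primitive character inducing $\psi\epsilon_t$, and let $\mathfrak r_t$ be its conductor. Then $M(\mathfrak c,\psi)$ has a basis indexed by the pairs $(t,\mathfrak b)$, with $\mathfrak b$ an integral ideal, such that*
$$4\,\mathfrak r_t^2\,\mathfrak s_t\,\mathfrak b^2\mid\mathfrak c .$$
*The corresponding basis element is $\vartheta_{t,\eta}$. Here $\eta$ is the nonzero function, unique up to a scalar, that is supported on the generators of $\mathfrak{ba}_t/\mathfrak r_t\mathfrak{ba}_t$ and satisfies $\eta(ux)=\psi_t(u)^{-1}\eta(x)$ for $u\in(\mathfrak o/\mathfrak r_t)^\times$.*

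Under the hypotheses of [AS], this is their basis.

*Proof.* By Shimura [S2], the $\vartheta_{t,\eta}$ span exactly the weight $1/2$ forms on congruence subgroups. Let $f=\sum_t\vartheta_{t,\eta_t}$ be such a form, with each $\eta_t$ even. Put $f^\sharp(z)=\prod_i(-\sqrt{-1}\,z_i)^{-1/2}f(-1/z)$.

*Reduction to two periodicity conditions.* The upper and lower unipotent subgroups of $\Gamma^1_{\mathfrak c}$ generate a subgroup that is dense in the congruence topology. This can be checked locally. At primes not dividing $\mathfrak c$, it is the generation of $SL_2$ of a local ring by elementary matrices. At a prime $v\mid\mathfrak c$, every element is a product of a lower unipotent, a matrix $\mathrm{diag}(a,a^{-1})$, and an upper unipotent. Every $a\in1+\mathfrak c_v$ arises in this way from a product of two unipotents, whose upper left entry is $1+xy$.

Apply this to $f/\theta_K$. We find that $f\in M(\mathfrak c)$ if and only if $f$ is periodic under $2\mathfrak d^{-1}$ and $f^\sharp$ is periodic under $2^{-1}\mathfrak{cd}$.

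*The first condition.* Different $t$ contribute different nonzero exponents. So the condition says that $\eta_t(x)\ne0$ implies $tx^2\in\mathfrak o$. Equivalently, $\eta_t$ is supported on $\mathfrak a_t$.

*The second condition.* On $\mathfrak a_t$, write $\eta_t(x)=\sum_y\hat\eta_t(y)e_K(xy)$, a finite sum over $y\in K/(\mathfrak a_t\mathfrak d)^{-1}$. By Poisson summation, $\vartheta_{t,\eta_t}^\sharp$ is a nonzero constant times
$$\sum_{y\in K}\hat\eta_t(y)\,e_K(y^2z/2t).$$
So the condition says that $(y\mathfrak a_t\mathfrak d)^2\mathfrak c(4\mathfrak s_t)^{-1}$ is integral whenever $\hat\eta_t(y)\ne0$.

The support of $\hat\eta_t$ is a union of cosets of $(\mathfrak a_t\mathfrak d)^{-1}$. Take the minimal valuation on a coset at each prime. The condition for the coset of $y$ becomes the integrality of
$$(y\mathfrak a_t\mathfrak d+\mathfrak o)^2\,\mathfrak c\,(4\mathfrak s_t)^{-1}.$$
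This holds exactly when $4\mathfrak s_t\mid\mathfrak c$ and $y\in(\mathfrak m_t\mathfrak a_t\mathfrak d)^{-1}$. So the second condition says that either $\eta_t=0$, or $4\mathfrak s_t\mid\mathfrak c$ and $\eta_t$ is periodic under $\mathfrak m_t\mathfrak a_t$. The nonconstant coefficients of $f$ determine the even periodic functions $\eta_t$, so the first assertion follows.

*Characters.* By strong approximation, each class in $\Gamma_{\mathfrak c}/\Gamma^1_{\mathfrak c}$ has a representative arbitrarily close to a diagonal matrix at any given finite set of primes. The standard formula for the diagonal torus in the Weil representation [Ge] shows that this class acts by
$$\eta_t(x)\mapsto\epsilon_t(d)\,\eta_t(dx).$$
Hence $f\in M(\mathfrak c,\psi)$ if and only if each $\eta_t$ transforms under $(\mathfrak o/\mathfrak c)^\times$ by $\psi_t^{-1}$.

The orbits of this group on $\mathfrak a_t/\mathfrak m_t\mathfrak a_t$ are the sets of generators of $\mathfrak{ba}_t/\mathfrak m_t\mathfrak a_t$, for $\mathfrak b\mid\mathfrak m_t$. The orbit indexed by $\mathfrak b$ carries such a function, unique up to a scalar, exactly when $\mathfrak r_t\mathfrak b\mid\mathfrak m_t$. That function is even because $\psi_t(-1)=1$. The functions in the theorem are triangular with respect to these orbit functions, ordered by divisibility of $\mathfrak b$. So they also form a basis. ∎
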